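# Support varieties of simple modules and baby Verma modules via the Casimir element

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected algebraic group in characteristic $p$. We determine the support variety, over the first Frobenius kernel, of every simple $G$-module and of every subquotient of a line bundle cohomology group on $G/B$. The result holds for all $p$, except $p=2$ in types $B,C,F$ and $p=3$ in type $G_2$. The previous general result for simple modules assumed Lusztig's character formula. For $p$ larger than the Coxeter number we also determine the support varieties of all baby Verma modules of the first Frobenius kernel. In both cases the answer is the asymptotic cone of the orbit of a semisimple element attached to the highest weight, under $G$ and under $B$ respectively.

## 1. Introduction

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$. Fix a maximal torus $T$ and the Borel subgroup $B=TU$ of the positive roots. The Lie algebras are $\mathfrak g,\mathfrak t,\mathfrak b,\mathfrak u$. Let $X\supset Q\supset\Phi$ be the weight lattice, the root lattice and the root system. Let $W$ be the Weyl group, $h$ the Coxeter number, and $G_r$ the $r$-th Frobenius kernel.

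We consider the simple modules $L(\lambda)$, the cohomology groups $H^i(\lambda)=R^i\mathrm{ind}_{B^-}^G\lambda$, and the baby Verma modules $Z(\lambda)=u(\mathfrak g)\otimes_{u(\mathfrak b)}k_\lambda$. Put
$$\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda+\rho,\alpha^\vee\rangle\in p\mathbb Z\}.$$

By [FP, J1], the support variety of a finite-dimensional $G_1$-module $M$ is
$$V(M)=\{x\in\mathfrak g: x^{[p]}=0,\ M\text{ is not free over }k[x]/(x^p)\}\cup\{0\}.$$
Its dimension is the complexity of $M$.

### Previous results

*Induced modules.* Suppose $p$ is good. Then $\Phi_\lambda$ is conjugate to the subsystem spanned by a set $I$ of simple roots. Nakano, Parshall and Vella [NPV] proved Jantzen's conjecture [J2] that $V(H^0(\lambda))=G\cdot\mathfrak u_I$, where $\mathfrak u_I$ is the nilradical of the parabolic subalgebra of $I$. The bad primes were treated in [UGA]. From these two papers we use the following statement, for dominant $\lambda$:
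$$V(H^0(\lambda))\text{ is irreducible of dimension }|\Phi|-|\Phi_\lambda|.\tag{1.1}$$

*Simple modules.* Drupieski, Nakano and Parshall [DNP] proved $V(L(\lambda))=V(H^0(\lambda))$ assuming that $p\ge h$ and that Lusztig's character formula holds for all restricted weights. Williamson [W] showed that this formula fails for $\mathrm{SL}_n$ at primes exponentially large in $n$. For $p$-regular weights, a related non-vanishing result in terms of tensor ideals is due to Gruber [Gr]. Sobaje [S1] reduced the problem for $G_r$ to that for $G_1$, for classical groups and large $p$.

*Line bundle cohomology.* Hardesty [Ha] computed $V(H^i(\lambda))$ for $\mathrm{SL}_3$.

*Baby Verma modules.* Farnsteiner and Röhrle [FR1, FR2] studied $V(Z(\lambda))$ in order to locate these modules in the Auslander–Reiten quiver. This variety lies in $\mathfrak u$, and it equals $\mathfrak u$ for $p$-regular $\lambda$. They proved that it is equidimensional when its dimension is $2$ and $p\ge7$ [FR2, Cor. 7.2].

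### New results

Normalize the $W$-invariant inner product so that $(\alpha,\alpha)=2$ for short roots, and put $q(\mu)=(\mu,\mu)/2$. In simply laced types all roots count as short. Call $p$ *special* if it divides $q(\alpha)$ for some root $\alpha$. This means $p=2$ in types $B_n,C_n$ $(n\ge2)$ and $F_4$, or $p=3$ in type $G_2$.

Let $T_{\rm ad}$ be the adjoint torus. Put $\mathfrak d=\operatorname{Lie}T_{\rm ad}=\operatorname{Hom}(Q,k)$ and $\tilde{\mathfrak g}=\mathfrak g\rtimes\mathfrak d$. Define
$$\sigma_\lambda\in\mathfrak d,\qquad \sigma_\lambda(\beta)=(\beta,\lambda+\rho)\bmod p .$$
The *asymptotic cone* of a subvariety $Y$ of a vector space is
$$\operatorname{As}(Y)=\Big\{x:(x,0)\in\overline{\{(ty,t):y\in Y,\ t\in k^\times\}}\Big\}$$
(compare [BK]). Since $G\cdot\sigma_\lambda\subset\sigma_\lambda+\mathfrak g$, the cones below lie in $\mathfrak g$.

**Theorem A.** *Assume that $p$ is not special. Let $\lambda\in X$, and let $M$ be a nonzero subquotient of some $H^i(\lambda)$. Then*
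$$V(M)=\operatorname{As}(G\cdot\sigma_\lambda).$$
*In particular, for every dominant $\lambda$,*
$$V(L(\lambda))=V(H^0(\lambda)),$$
*and $L(\lambda)$ has complexity $|\Phi|-|\Phi_\lambda|$ over $G_1$. For good $p$ this variety is $G\cdot\mathfrak u_I$.*

In types $A$, $D$ and $E$ there is no restriction on $p$. In general some restriction is necessary. For $\mathrm{Sp}_4$, $p=2$ and $\lambda=\epsilon_1+\epsilon_2$, a long root vector acts freely on the $4$-dimensional module $L(\lambda)$. It cannot act freely on the $5$-dimensional module $H^0(\lambda)$.

**Theorem B.** *Assume $p>h$. For every $\lambda\in X$,*
$$V(Z(\lambda))=\operatorname{As}(B\cdot\sigma_\lambda).$$
*This variety has pure dimension $\frac12(|\Phi|-|\Phi_\lambda|)$. Its components are closures of orbital varieties of the dense orbit in $G\cdot\mathfrak u_I$.*

The inclusion $\supseteq$ in Theorem B is proved for all $p$. By the depth reduction of [FR2, Thm. 6.2], Theorem B also gives the varieties of the baby Verma modules of $G_r$ with $\lambda+\rho\in p^{r-1}X$. We do not determine them for the other weights when $r>1$.

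For $p\ge h$, the support variety of the trivial $G_r$-module is identified with the variety of commuting $r$-tuples of nilpotent elements of $\mathfrak g$ (see §7). Put $\kappa=\sum_{\alpha>0}\langle\rho,\alpha^\vee\rangle$. For example, $\kappa=(n^3-n)/6$ for $\mathrm{SL}_n$ and $\kappa=1240$ for $E_8$. Theorem A and Sobaje's argument give the following.

**Theorem C.** *Assume $p>\max(h,\kappa)$. Let $\lambda=\sum_i p^i\lambda_i$ with all $\lambda_i$ restricted. For every $r\geq1$, the $G_r$-support variety of $L(\lambda)$ consists of the commuting tuples $(x_0,\dots,x_{r-1})$ such that*
$$x_{r-1-i}\in\operatorname{As}(G\cdot\sigma_{\lambda_i})\qquad(0\le i<r).$$

### Method

The lower bounds in [NPV, DNP, Ha] come from characters. Our proof needs no knowledge of the characters of simple modules.

We use the description of support by hypersurfaces, due to Avramov and Buchweitz [AB] and developed for Hopf algebras by Negron and Pevtsova [NP]. The new step is to allow the equation of the hypersurface to involve the Casimir element. This exhibits $V(M)$ as the fibre at $t=0$ of a closed cone in $\tilde{\mathfrak g}\times k$. A highest weight of $M$ produces a semisimple point in the fibre at $t=1$. The orbit of that point then degenerates into $V(M)$.

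For baby Verma modules we also show that the fibre at $t=0$ has no further components. This uses the Hecke category action of Bezrukavnikov and Riche [BR].

## 2. Asymptotic cones and the Casimir element

If $Y$ is irreducible, then $\operatorname{As}(Y)$ is a hyperplane section of an irreducible cone of dimension $\dim Y+1$. Hence it has pure dimension $\dim Y$. It does not change when $Y$ is translated by a vector.

Let $\tilde G=G\rtimes T_{\rm ad}$. This is a split reductive group defined over $\mathbb Z$, with Lie algebra $\tilde{\mathfrak g}$. Its maximal torus $\tilde T=T\times T_{\rm ad}$ has character group $X\oplus Q$, and its roots are the pairs $(\alpha,\alpha)$. An element of $\tilde{\mathfrak t}=\operatorname{Lie}\tilde T$ on which all roots vanish is fixed by $G$.

**Lemma 2.1.** *The cone $\mathcal C_\lambda=\operatorname{As}(G\cdot\sigma_\lambda)$ depends only on $W\cdot\lambda+pX$ (dot action). If $p$ is not special, then*
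$$\dim G\cdot\sigma_\lambda=|\Phi|-|\Phi_\lambda|=2\dim B\cdot\sigma_\lambda .$$

*Proof.* We have $\sigma_{\lambda+p\nu}=\sigma_\lambda$. For $w\in W$, all roots vanish on $w\sigma_\lambda-\sigma_{w\cdot\lambda}$. So the orbits of $\sigma_\lambda$ and $\sigma_{w\cdot\lambda}$ are translates of each other.

The value of a root $\alpha$ on $\sigma_\lambda$ is $q(\alpha)\langle\lambda+\rho,\alpha^\vee\rangle$. For non-special $p$, it is zero exactly when $\alpha\in\Phi_\lambda$. Thus $[\mathfrak g,\sigma_\lambda]=\bigoplus_{\alpha\notin\Phi_\lambda}\mathfrak g_\alpha$, while $T$ and the root groups of $\Phi_\lambda$ fix $\sigma_\lambda$. This gives the dimension of the $G$-orbit. The same argument applies to $B$. ∎

We pass to $\tilde G$ because it has an integral Casimir element. Define a function on $X\oplus Q$ by
$$\phi(\mu,\beta)=(\beta,\mu+\rho)-q(\beta)=q(\mu+\rho)-q(\mu-\beta+\rho).$$
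The first expression shows that $\phi$ is a polynomial with integer coefficients, so $\phi\in S(\tilde{\mathfrak t}_{\mathbb Z})$. With a Chevalley basis $\{e_\alpha\}$, put
$$\Omega=\phi+\sum_{\alpha>0}q(\alpha)\,e_{-\alpha}e_\alpha\in U(\tilde{\mathfrak g}_{\mathbb Z}).$$

The second expression for $\phi$ shows that, over $\mathbb Q$, the element $\Omega$ is a Casimir element of $\mathfrak g$ plus a polynomial in the centre of $\tilde{\mathfrak g}$. So $\Omega$ is $\tilde G$-invariant over $\mathbb Q$, hence over $\mathbb Z$, hence over $k$.

We record two properties of $\phi$ over $k$.

**(C1)** The mixed term $(\beta,\mu)$ of $\phi$ is nonzero modulo $p$. Indeed, a short simple root pairs to $1$ with its fundamental weight.

**(C2)** The differential of $\phi$ at $(\mu,\beta)$ is the element of $\tilde{\mathfrak t}$ given by
$$(\mu',\beta')\longmapsto(\beta',\mu+\rho)+(\beta,\mu'-\beta').$$
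It is defined over $\mathbb F_p$, and it is the sum of $\sigma_\mu$ and a $G$-fixed element. For $\beta=0$ it equals $\sigma_\mu$.

## 3. The extended support variety

Let $A=U(\tilde{\mathfrak g})$ and $\xi(x)=x^p-x^{[p]}$. The map $\xi$ is $p$-semilinear and $G$-equivariant, and its values are central. The algebra $A$ is a domain of finite global dimension. It is free of finite rank over the polynomial algebra on $\xi(\tilde{\mathfrak g})$.

Let $\tilde u=A/(\xi(\tilde{\mathfrak g}))$ be the restricted enveloping algebra. Since $\mathfrak d$ is toral, every $x\in\tilde{\mathfrak g}$ with $x^{[p]}=0$ lies in $\mathfrak g$. So a $\tilde u$-module has the same support variety over $\tilde{\mathfrak g}$ as over $\mathfrak g$.

We recall the Eisenbud–Shamash construction [E, §7]. It applies unchanged to central elements of a noncommutative ring; compare [NP].

Let $\mathfrak a$ be a finite-dimensional central subspace of $A$ that kills two finite-dimensional modules $M$ and $N$. Choose a basis $f_i$ of $\mathfrak a$, and give the dual coordinates $\tau_i\in k[\mathfrak a]$ cohomological degree $2$. Let $P\to M$ be a finite resolution by finitely generated projective $A$-modules.

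There is an element $D\in\operatorname{End}_A(P)\otimes k[\mathfrak a]$ of degree $1$, with constant term the differential of $P$, such that
$$D^2=\sum_i f_i\tau_i .$$
Its linear terms are null-homotopies for the $f_i$. The higher terms exist because $\operatorname{End}_A(P)$ has no cohomology in negative degrees.

Composition with $D$ is a differential on $\operatorname{Hom}_A(P,N)\otimes k[\mathfrak a]$. Its cohomology $\mathcal H_{\mathfrak a}(M,N)$ is a finitely generated graded $k[\mathfrak a]$-module. It has the following properties.

**(E1)** If the $f_i$ form a regular sequence, then $\mathcal H_{\mathfrak a}(M,N)=\operatorname{Ext}^*_{A/(\mathfrak a)}(M,N)$. The $\tau_i$ act as the Eisenbud operators, which are independent of the choices [E, §§1, 7].

**(E2)** For $\mathfrak a=\xi(\tilde{\mathfrak g})$, this is the usual action on $\operatorname{Ext}^*_{\tilde u}(M,N)$ by cup product through Hochschild's map $\tilde{\mathfrak g}^{*(1)}\to H^2(\tilde u,k)$.

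Indeed, for $M=k$ the operators are the classes of the central extension $A\to\tilde u$, which are Hochschild's classes. The elements $\xi(x)$ are primitive and kill $M$. So if $(P,D)$ is chosen for $k$, then $(P\otimes M,D\otimes1)$ serves for $M$.

By [FP, J1], it follows that for $M\neq0$ the supports of these modules, with $N$ simple, have union $\xi(V(M))$.

**(E3)** Let $\mathfrak a'\subset\mathfrak a$ be a hyperplane with equation $\tau=0$, and use the restriction of $D$ to $\mathfrak a'$. There is a long exact sequence
$$\cdots\to\mathcal H^{i-2}_{\mathfrak a}\xrightarrow{\ \tau\ }\mathcal H^i_{\mathfrak a}\to\mathcal H^i_{\mathfrak a'}\to\mathcal H^{i-1}_{\mathfrak a}\to\cdots .$$
By Nakayama's lemma, $\operatorname{supp}\mathcal H_{\mathfrak a'}=\mathfrak a'\cap\operatorname{supp}\mathcal H_{\mathfrak a}$. By induction, this equality holds for every subspace $\mathfrak a'$.

Now let $M\ne0$ be a finite-dimensional $\tilde u$-module on which $\Omega$ acts as a scalar $c$. For $(x,t)\in\tilde{\mathfrak g}\times k$, put
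$$f_{x,t}=\xi(x)+t^p(\Omega-c).$$
This central element kills $M$. By (C1) and the PBW theorem, it is nonzero unless $(x,t)=0$. We identify $\tilde{\mathfrak g}\times k$ with
$$\mathfrak a=\xi(\tilde{\mathfrak g})\oplus k(\Omega-c)$$
through the homeomorphism $(x,t)\mapsto f_{x,t}$. Define
$$\widehat V(M)=\{(x,t)\neq0:\ M\text{ has infinite projective dimension over }A/(f_{x,t})\}\cup\{0\}.$$

**Proposition 3.1.** *We have $\widehat V(M)=\bigcup_N\operatorname{supp}\mathcal H_{\mathfrak a}(M,N)$, where $N$ runs through the finitely many simple modules killed by $\mathfrak a$. Hence $\widehat V(M)$ is a closed cone. Moreover*
$$\widehat V(M)\cap\{t=0\}=V(M)\times\{0\}.$$

*Proof.* Let $0\ne f\in\mathfrak a$. Apply (E3) and (E1) to the line $kf$. They show that $f\in\operatorname{supp}\mathcal H_{\mathfrak a}(M,N)$ if and only if $\operatorname{Ext}^i_{A/(f)}(M,N)\ne0$ for infinitely many $i$.

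Suppose a simple $A/(f)$-module $N$ is not killed by $\mathfrak a$. Then some central element kills $M$ and is invertible on $N$, so all these Ext groups vanish.

The ring $A/(f)$ is finite over a finitely generated central subalgebra. So projective dimensions of finitely generated modules are detected by Ext into simple modules. This proves the first assertion. The last follows from (E3) and (E2), applied to the hyperplane $\xi(\tilde{\mathfrak g})$. ∎

## 4. The lower bound and Theorem A

**Theorem 4.1.** *Let $p$ be arbitrary. Let $M$ be a finite-dimensional $\tilde G_1\tilde T$-module on which $\Omega$ acts as a scalar $c$. Let $\tilde\mu=(\mu,\beta)$ be a maximal weight of $M$, and put $\sigma=d\phi_{\tilde\mu}$. Then*
$$(\sigma,1)\in\widehat V(M).$$
*Suppose also that $\Gamma\subset G$ is a closed connected subgroup, and that the $\tilde{\mathfrak g}$-module $M$ is isomorphic to its twist by every element of $\Gamma$. Then*
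$$\operatorname{As}(\Gamma\cdot\sigma_\mu)\subset V(M).$$

*Proof.* Since $\sigma$ is defined over $\mathbb F_p$, we have $\sigma^{[p]}=\sigma$. Put $f=f_{\sigma,1}$ and
$$f_0=\sigma^p-\sigma+\phi-c\in S(\tilde{\mathfrak t})=k[\tilde{\mathfrak t}^*].$$
Then $f-f_0\in\mathfrak u^-A$, and $f_0\ne0$ by (C1).

The action of $\Omega$ on $M_{\tilde\mu}$ shows that $c=\phi(\tilde\mu)$. Hence $f_0(\tilde\mu)=0$. The differential of $f_0$ at $\tilde\mu$ is $-\sigma+\sigma=0$. So the ring
$$R=S(\tilde{\mathfrak t})/(f_0)$$
is singular at the point $\tilde\mu$.

Put $\bar A=A/(f)$. It is graded by the characters of $\tilde T$, because $f$ has weight zero. On
$$A/\mathfrak u^-A\cong S(\tilde{\mathfrak t})\otimes U(\mathfrak u)$$
the element $f$ acts as multiplication by $f_0$, which is injective. The sequence $0\to A\xrightarrow{f}A\to\bar A\to0$ is a free resolution of $\bar A$ over $U(\mathfrak u^-)$. It therefore gives
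$$H_i(\mathfrak u^-,\bar A)=0\quad(i>0),\qquad H_0(\mathfrak u^-,\bar A)\cong R\otimes U(\mathfrak u).\tag{4.1}$$
Here $H_*$ is ordinary Lie algebra homology.

Suppose that $M$ has finite projective dimension over $\bar A$. Truncating a graded free resolution gives a finite resolution $P\to M$ by graded summands of graded free $\bar A$-modules. By (4.1), the complex $P/\mathfrak u^-P$ computes $H_*(\mathfrak u^-,M)$, and its graded pieces are complexes of projective $R$-modules.

Since $\tilde\mu$ is maximal, $(\Lambda^i\mathfrak u^-\otimes M)_{\tilde\mu}=0$ for $i>0$. So the piece of degree $\tilde\mu$ is a finite projective resolution of $M_{\tilde\mu}$ over $R$. But $M_{\tilde\mu}$ is a nonzero direct sum of copies of the residue field at a singular point of $R$. This contradicts the Auslander–Buchsbaum–Serre theorem. Thus $(\sigma,1)\in\widehat V(M)$.

An element $g\in G$ sends $f_{x,t}$ to $f_{gx,t}$. Under the additional hypothesis, $\widehat V(M)$ is therefore $\Gamma$-stable. It contains $(t\,g\sigma,t)$ for all $g\in\Gamma$ and $t\in k$. By Proposition 3.1, $\operatorname{As}(\Gamma\cdot\sigma)\subset V(M)$. Finally, $\Gamma\cdot\sigma$ is a translate of $\Gamma\cdot\sigma_\mu$ by (C2). ∎

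**Proof of Theorem A.** The module $H^i(\lambda)$ is the restriction to $G$ of the cohomology of the $\tilde G$-equivariant line bundle $\mathcal L(\lambda,0)$. Its $\tilde T$-weights have the form $(\lambda+\beta,\beta)$. So its $T$-weight spaces are $\tilde T$-weight spaces, and every $G$-subquotient is a $\tilde G$-subquotient.

In characteristic zero, $\Omega$ acts on the sheaf $\mathcal L(\lambda,0)$ by the Harish-Chandra scalar $\phi(\lambda,0)=0$. The sheaf and the operator are defined over $\mathbb Z$, and the sheaf is torsion-free. So $\Omega$ also acts as zero over $k$. Therefore it kills $H^i(\lambda)$ and $M$.

Let $\mu$ be a maximal weight of $M$. By the linkage principle [J3, II.6], $\mu\in W\cdot\lambda+pX$. Theorem 4.1 with $\Gamma=G$ and Lemma 2.1 give
$$\mathcal C_\lambda\subset V(M).\tag{4.2}$$

Apply (4.2) to $H^0(\nu)$ with $\nu$ dominant. The closed set $\mathcal C_\nu$ has dimension $|\Phi|-|\Phi_\nu|$. So (1.1) forces $V(H^0(\nu))=\mathcal C_\nu$.

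In a short exact sequence, the variety of each term lies in the union of the other two. The composition factors of $H^0(\nu)/L(\nu)$ have smaller highest weights linked to $\nu$. Induction therefore gives $V(L(\nu))\subset\mathcal C_\nu$.

All composition factors of $M$ have highest weights linked to $\lambda$. Hence $V(M)\subset\mathcal C_\lambda$. ∎

## 5. Baby Verma modules

Regard $Z(\lambda)$ as the baby Verma module for $\tilde{\mathfrak g}$ of highest weight $(\lambda,0)$. It is killed by $\Omega$, and it has a compatible $B$-action. Theorem 4.1 gives, for every $p$,
$$\operatorname{As}(B\cdot\sigma_\lambda)\subset V(Z(\lambda)).\tag{5.1}$$

For the rest of this section and in §6, assume $p>h$. Put $n=\frac12|\Phi_\lambda|$ and $d=|\Phi^+|-n$.

We have $V(Z(\lambda))\subset\mathfrak u$ by [FR2, Prop. 1.2]. Applying Theorem A to the composition factors gives $V(Z(\lambda))\subset\mathcal C_\lambda$. There are finitely many nilpotent orbits $\mathbb O$, and each satisfies $\dim(\mathbb O\cap\mathfrak u)=\frac12\dim\mathbb O$ by the theorem of Spaltenstein and Steinberg [J4, §10]. Hence
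$$V(Z(\lambda))\subset\mathfrak u\cap\mathcal C_\lambda,\qquad \dim V(Z(\lambda))\le d.\tag{5.2}$$

**Lemma 5.1.** *The set $Y=\{x:(x,1)\in\widehat V(Z(\lambda))\}$ equals $\overline{B\cdot\sigma_\lambda}$.*

*Proof.* The universal Verma module $\mathbb M=A/A\mathfrak u$ is free over the polynomial ring
$$\mathcal O=S(\xi(\mathfrak u^-))\otimes S(\tilde{\mathfrak t}),$$
which acts by right multiplication. We have $Z(\lambda)=\mathbb M\otimes_{\mathcal O}\mathcal O/\mathfrak m$, where $\mathfrak m$ is the maximal ideal given by $\xi(\mathfrak u^-)=0$ and the weight $(\lambda,0)$.

Write $x=x_-+x_0+x_+$ in $\mathfrak u^-\oplus\tilde{\mathfrak t}\oplus\mathfrak u$. The element $f=f_{x,1}$ acts on $\mathbb M$ as
$$\bar f=\xi(x_-)+\xi(x_0)+\phi\in\mathfrak m.$$
The class of $\bar f$ in $\mathfrak m/\mathfrak m^2=\xi(\mathfrak u^-)\oplus\tilde{\mathfrak t}$ is $\xi(x_-)+(\sigma_\lambda-x_0^{[p]})$. The $p$-map is bijective on $\tilde{\mathfrak t}$ and fixes $\sigma_\lambda$. So this class is nonzero when $x\notin\sigma_\lambda+\mathfrak u$.

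In that case $\mathcal O/\mathfrak m$ has a finite projective resolution over $\mathcal O/(\bar f)$. Tensoring with $\mathbb M/f\mathbb M$ gives a finite resolution of $Z(\lambda)$ by summands of sums of copies of $\mathbb M/f\mathbb M$. This last module has finite projective dimension over $A/(f)$, because $f$ is injective on $\mathbb M$ and $A$ has finite global dimension. So $x\notin Y$. We have shown $Y\subset\sigma_\lambda+\mathfrak u$.

By Proposition 3.1 and (5.2), $\dim Y=\dim\operatorname{As}(Y)\le d$. The set $Y$ is closed and $B$-stable, and it contains $\sigma_\lambda$. A regular dominant cocharacter contracts $\sigma_\lambda+\mathfrak u$ to $\sigma_\lambda$. So every irreducible component of $Y$ contains $\sigma_\lambda$, and hence contains the $d$-dimensional orbit $B\cdot\sigma_\lambda$. The lemma follows. ∎

For bounded complexes $M,E$ of finite-dimensional $G_1$-modules, write
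$$\operatorname{Ext}(M,E)=\bigoplus_i\operatorname{Hom}_{D^b(G_1)}(M,E[i]).$$
This is a finitely generated graded module over $k[\mathfrak g]$. Here linear forms have degree $2$, and we suppress the Frobenius twist. The next statement is proved in §6.

**Proposition 5.2.** *Let $\mathfrak p\subset k[\mathfrak g]$ be the prime ideal of an irreducible component of $V(Z(\lambda))$. There is a complex $E$ such that $\operatorname{Ext}(Z(\lambda),E)$ is concentrated in degrees of one parity and has nonzero localization at $\mathfrak p$.*

**Proof of Theorem B.** Let $C$ be a component of $V(Z(\lambda))$, with prime ideal $\mathfrak p$. For every $E$, the module $\operatorname{Ext}(Z(\lambda),E)_{\mathfrak p}$ has finite length. Put
$$\chi(E)=\operatorname{length}\operatorname{Ext}^{\rm ev}(Z(\lambda),E)_{\mathfrak p}-\operatorname{length}\operatorname{Ext}^{\rm odd}(Z(\lambda),E)_{\mathfrak p}.$$
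This function is additive on distinguished triangles. By Proposition 5.2 it is not identically zero. So $\chi(L)\ne0$ for some simple $G_1$-module $L$.

Since $p>h$, the algebra $\tilde{\mathfrak g}$ is the direct product of $\mathfrak g$ and its toral centre. Let the centre act on $L$ by the same character as on $Z(\lambda)$. Then $\operatorname{Ext}(Z(\lambda),L)=\operatorname{Ext}^*_{\tilde u}(Z(\lambda),L)$. This group is nonzero, so $\Omega$ kills $L$. Thus $\mathcal H=\mathcal H_{\mathfrak a}(Z(\lambda),L)$ is defined, and its support lies in $\widehat V(Z(\lambda))$.

By Lemma 5.1,
$$\widehat V(Z(\lambda))=\overline{\{(ty,t):y\in B\cdot\sigma_\lambda,\ t\ne0\}}\ \cup\ \big(V(Z(\lambda))\times\{0\}\big).$$
Suppose $C\not\subset\operatorname{As}(B\cdot\sigma_\lambda)$. Then $C\times\{0\}$ is an irreducible component of this set. So $\mathcal H$ has finite length at its generic point.

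Localize there the sequence (E3) for the hyperplane $\xi(\tilde{\mathfrak g})$. Its third term is $\operatorname{Ext}(Z(\lambda),L)_{\mathfrak p}$. Since $\tau$ has even degree, the two contributions of $\mathcal H$ to the Euler characteristic cancel. Hence $\chi(L)=0$, a contradiction.

Together with (5.1), this proves the equality. The cone has pure dimension $d$ by §2. The non-dense orbits in $\mathcal C_\lambda$ meet $\mathfrak u$ in dimension less than $d$. So each component is the closure of a component of $\mathbb O\cap\mathfrak u$, where $\mathbb O$ is the dense orbit. ∎

**Example.** Suppose $\Phi_\lambda=\{\pm\beta\}$, and write the positive root $\beta$ as $\sum n_\alpha\alpha$ in terms of simple roots. Then $B\cdot\sigma_\lambda-\sigma_\lambda$ is a smooth $T$-stable hypersurface in $\mathfrak u$ whose equation has linear term $x_\beta$.

The top-degree part of this equation is a $B$-semi-invariant of the same weight as $x_\beta$. It has no zeros among the regular nilpotent elements, so it is a multiple of $\prod x_\alpha^{n_\alpha}$. Therefore
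$$V(Z(\lambda))=\bigcup_{n_\alpha>0}\{x\in\mathfrak u:x_\alpha=0\}.$$

## 6. Proof of Proposition 5.2

### 6.1. Translation functors

We use the standard properties of translation functors in [J3, II.7 and II.9.22]. Let $W_p$ be the affine Weyl group, with length function $\ell$. Let $\mathrm{Rep}_0$ be the principal block of $G$. Put $Z_w=Z(w\cdot0)$ for $w\in W_p$.

For $\nu\in X$ in the closed fundamental alcove, let $\Lambda$ be the simple $G$-module with extremal weight $\nu$. On $G_1$-modules of the relevant linkage classes, put
$$T_0^\nu=\mathrm{pr}_\nu(\Lambda\otimes-),\qquad T_\nu^0=\mathrm{pr}_0(\Lambda^*\otimes-).$$
Here $\mathrm{pr}_\nu$ projects to the linkage class $W\cdot\nu+pX$. Since $p\nmid|X/Q|$, we have $(W\cdot\nu+pX)\cap(\nu+Q)=W_p\cdot\nu$. So these functors agree with the usual ones on $G$-modules and $G_1T$-modules. They are biadjoint, and the adjunction isomorphisms on $\operatorname{Ext}$ are $k[\mathfrak g]$-linear.

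Let $s$ be a simple reflection of $W_p$, and take $\nu$ with stabilizer $\{1,s\}$. Put $\Theta=\Theta_s=T_\nu^0T_0^\nu$. Let $\eta^0:\mathrm{Id}\to\Theta$ and $\varepsilon^0:\Theta\to\mathrm{Id}$ be the adjunction maps given by coevaluation and evaluation. Form the total complexes
$$\Theta^-E=[E\xrightarrow{\eta^0}\Theta E],\qquad\Theta^+E=[\Theta E\xrightarrow{\varepsilon^0}E],$$
with $\Theta E$ unshifted. There are $k[\mathfrak g]$-linear isomorphisms
$$\operatorname{Ext}(M,\Theta^\pm E)\cong\operatorname{Ext}(\Theta^\mp M,E).\tag{6.1}$$

For the upper sign, both sides are the $G_1$-cohomology of
$$[\operatorname{Hom}_k(T_0^\nu M,T_0^\nu E)\to\operatorname{Hom}_k(M,E)],$$
where the map is the partial trace over $\Lambda$. Indeed, $\operatorname{Hom}_k(T_0^\nu M,T_0^\nu E)$ and $\operatorname{Hom}_k(M,\Theta E)$ are both summands of $\operatorname{Hom}_k(\Lambda\otimes M,T_0^\nu E)$. Their complements have no $G_1$-cohomology, by linkage. On the second summand the partial trace is composition with $\varepsilon^0$. This identifies the left side, and the right side is symmetric. For the lower sign, argue in the same way with $g\mapsto1_\Lambda\otimes g$ in place of the partial trace.

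If $w\cdot0<ws\cdot0$, there is an exact sequence
$$0\to Z_{ws}\to\Theta Z_{ws}\cong\Theta Z_w\to Z_w\to0.$$
Its maps are $\eta^0$ and $\varepsilon^0$ up to scalars, because the relevant $G_1T$-Hom spaces are one-dimensional by adjunction. So (6.1) gives
$$\operatorname{Ext}(Z_w,\Theta^-E)\cong\operatorname{Ext}(Z_{ws},E),\qquad\operatorname{Ext}(Z_{ws},\Theta^+E)\cong\operatorname{Ext}(Z_w,E).\tag{6.2}$$

### 6.2. Test complexes

By Frobenius reciprocity, the action of $k[\mathfrak g]$ on $\operatorname{Ext}(Z_w,E)$ factors through $H^*(B_1,k)=k[\mathfrak u]$. Call $E\in D^b(\mathrm{Rep}_0)$ a *test complex of parity $e$* if, for all $w\in W_p$, the module $\operatorname{Ext}(Z_w,E)$ is free over $k[\mathfrak u]$ and lies in degrees congruent to $\ell(w)+e$ modulo $2$.

The trivial module is a test complex of parity $0$. Indeed, $\operatorname{Ext}(Z_w,k)=H^*(B_1,k_{-w\cdot0})$. This is free of rank one, with generator in degree $\ell(\bar w)$, where $\bar w$ is the image of $w$ in $W$ ([AJ]; [J3, II.12]).

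**Lemma 6.1.** *Test complexes generate $D^b(\mathrm{Rep}_0)$ as a triangulated category.*

*Proof.* **Step 1: the Hecke relations.** The main theorem of [BR] states that, for $p>h$, the Hecke category of $W_p$ defined in [EW] acts on $\mathrm{Rep}_0$, with the generator $B_s$ acting as $\Theta_s$. We need only the following consequences.

There is a finite-dimensional $W_p$-module $\mathsf V$ whose elements act as natural endomorphisms of the identity functor. For each $s$ there are $b=b_s\in\mathsf V$ and $0\neq a=a_s\in\mathsf V^*$ with $sv=v-a(v)b$. The $b_s$ with $s\in W$ span $\mathsf V$. There are natural maps $\eta:\mathrm{Id}\to\Theta$ and $\varepsilon:\Theta\to\mathrm{Id}$ such that
$$\varepsilon_M\eta_M=b_M,\qquad v_{\Theta M}=\Theta((sv)_M)+a(v)\,\eta_M\varepsilon_M\quad(v\in\mathsf V).\tag{6.3}$$
Moreover, $\Theta(\eta_M)$ is split injective and $\Theta(\varepsilon_M)$ is split surjective. These are the barbell, polynomial forcing and unit relations of [EW].

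By adjunction, $\eta=T_\nu^0(\psi)\circ\eta^0$ for a natural endomorphism $\psi$ of $T_0^\nu$. Let $M$ be simple with $T_0^\nu M\ne0$. Then $T_0^\nu M$ is simple, and $\eta_M\ne0$ because $\Theta M\neq0$. So $\psi_M$ is invertible. By exactness, $\psi$ is invertible on all modules.

The same argument applies to $\varepsilon$. Hence we may use $\eta$ and $\varepsilon$ to form $\Theta^\pm E$.

**Step 2: curved complexes.** This construction is modelled on the monodromic complexes of [AMRW]. Let $\Sigma=S(\mathsf V^*)$, with $\mathsf V^*$ in degree $2$. Let $\omega\in\mathsf V\otimes\mathsf V^*$ be the canonical element.

A *curved complex* is a bounded graded object $E$ of $\mathrm{Rep}_0$ together with an element $D\in\operatorname{End}(E)\otimes\Sigma$ of degree $1$ such that $D^2=\omega$. Setting $\mathsf V^*=0$ gives its *underlying complex*.

For $s\in W$ we have $\Theta_sk=0$. So $\mathsf V$ acts as zero on $k$ by (6.3), and $(k,0)$ is a curved complex.

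Given $(E,D)$ and $s$, let $D'$ be obtained by applying $s$ to the coefficients in $\Sigma$. Then $D-D'$ is divisible by $a$, and we put $\partial=(D-D')/a$. We have
$$D'^2=\omega-ab,\qquad\partial D+D'\partial=b,\qquad\Theta(D')^2+a\eta\varepsilon=\omega.$$
The first identity holds because $(1\otimes s)\omega=(s\otimes1)\omega=\omega-ab$. The second comes from dividing $D^2-D'^2=ab$ by $a$. The third is (6.3).

On $\Xi_sE=E[1]\oplus\Theta E\oplus E[-1]$, define
$$\mathbf D=\begin{pmatrix}-D&0&0\\ \eta&\Theta(D')&a\eta\\ \partial&\varepsilon&-D'\end{pmatrix}.$$
The diagonal entries of $\mathbf D^2$ all equal $\omega$. The entries $(2,3)$ and $(3,2)$ vanish by naturality. The entry $(2,1)$ is $\eta(-D+D'+a\partial)=0$. The entry $(3,1)$ is $-\partial D+b-D'\partial=0$. The entries $(1,2)$ and $(1,3)$ are zero. So $\Xi_sE$ is again a curved complex.

Its underlying complex fits into two distinguished triangles:
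$$E[-1]\to\Xi_sE\to\Theta^-E\to,\qquad\Theta^+E\to\Xi_sE\to E[1]\to.\tag{6.4}$$

**Step 3: freeness and parity.** Suppose the underlying complex of $E$ is a test complex of parity $e$. Let $w\cdot0<ws\cdot0$. Apply $\operatorname{Ext}(Z_w,-)$ to the first triangle in (6.4), and $\operatorname{Ext}(Z_{ws},-)$ to the second.

By (6.2), in each case the two outer terms are free and have the same parity. This parity is $\ell(w)+e+1$ in the first case and $\ell(ws)+e+1$ in the second. So the connecting maps vanish, and the middle term is free of that parity. Thus $\Xi_sE$ is a test complex of parity $e+1$.

**Step 4: generation.** All the complexes $\Xi_{s_1}\cdots\Xi_{s_m}k$ are therefore test complexes. By (6.4), the triangulated category they generate is stable under every $\Theta_s$. It also contains $k$.

For dominant weights $w\cdot0<ws\cdot0$ there are exact sequences
$$0\to H^0(w\cdot0)\to\Theta_sH^0(w\cdot0)\to H^0(ws\cdot0)\to0.$$
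By induction, the category contains all induced modules of the block. Hence it contains all simple modules of the block. ∎

### 6.3. Parity at singular weights

Write $\lambda=y\cdot\nu$, with $y\in W_p$ and $\nu$ in the closed fundamental alcove. Put $K=T_\nu^0Z(\lambda)$.

**Lemma 6.2.** *For every test complex $E$, the module $\operatorname{Ext}(K,E)$ is concentrated in degrees of one parity.*

*Proof.* **A short filtration.** As a $G_1T$-module, $K$ is filtered by the $Z_w$ whose alcoves contain $\lambda$ in their closure. Put
$$\delta(w)=\sum_{\alpha>0}\big\lfloor\langle w\cdot0+\rho,\alpha^\vee\rangle/p\big\rfloor .$$
Then $\delta(w)\equiv\ell(w)\pmod2$. Among the alcoves in question, only the $n$ summands with $\alpha\in\Phi_\lambda$ vary, and each takes two consecutive values. So $\delta$ takes at most $n+1$ values on them.

If $\operatorname{Ext}^1_{G_1T}(Z_w,Z_{w'})\ne0$, then $w\ne w'$ and $w\cdot0\uparrow w'\cdot0$. This follows from strong linkage and the baby Verma filtration of the projective cover of $Z_w$ [J3, II.9.15, II.11.4]. In that case $\delta(w)<\delta(w')$ by [J3, II.6.6].

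We can therefore rearrange the filtration as
$$K=K_0\supset K_1\supset\dots\supset K_{n+1}=0,$$
where each $K_i/K_{i+1}$ is a direct sum of modules $Z_w$ with a single value of $\delta$. In particular, $\operatorname{Ext}(K/K_1,E)$ has one parity. It remains to show that
$$\operatorname{Ext}(K/K_1,E)\to\operatorname{Ext}(K,E)\tag{6.5}$$
is surjective. We use the standard ghost lemma argument.

**Surjectivity.** We have $V(K)\subset V(Z(\lambda))$, and this has codimension at least $n$ in $\mathfrak u$ by (5.2). So there are homogeneous elements $\zeta_1,\dots,\zeta_n\in k[\mathfrak g]$ that annihilate $\operatorname{Ext}(K,K)$ and form a regular sequence on $k[\mathfrak u]$. They annihilate $\operatorname{Ext}(K,-)$.

Put $E_0=E$, and choose distinguished triangles in $D^b(G_1)$:
$$E_j\to E_{j-1}\xrightarrow{\ \zeta_j\ }E_{j-1}[\deg\zeta_j]\to .$$
The module $\operatorname{Ext}(Z_w,E)$ is free. By induction on $j$, the element $\zeta_j$ is injective on $\operatorname{Ext}(Z_w,E_{j-1})$, and $\operatorname{Ext}(Z_w,E_j)$ is a shift of the quotient of $\operatorname{Ext}(Z_w,E)$ by $(\zeta_1,\dots,\zeta_j)$. Hence
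$$\operatorname{Ext}(Z_w,E_j)\to\operatorname{Ext}(Z_w,E_{j-1})\quad\text{is zero for all }w\text{ and }j.\tag{6.6}$$

On the other hand, $\operatorname{Ext}(K,E_j)\to\operatorname{Ext}(K,E_{j-1})$ is surjective, since $\zeta_j$ acts as zero. So any morphism $g:K\to E[i]$ lifts to $E_n[i]$.

By (6.6), the resulting map to $E_{n-1}[i]$ vanishes on $K_n$, so it factors through $K/K_n$. The next composite $K/K_n\to E_{n-2}[i]$ vanishes on $K_{n-1}/K_n$, so it factors through $K/K_{n-1}$. After $n$ steps, $g$ factors through $K/K_1$. This proves that (6.5) is surjective. ∎

**Proof of Proposition 5.2.** Choose a simple $G_1$-module $L(\mu)$, with $\mu$ restricted, such that $\operatorname{Ext}(Z(\lambda),L(\mu))_{\mathfrak p}\ne0$. Then $\mu\in W\cdot\nu+pX$. So there is a dominant $\gamma$ with $\mu+p\gamma\in W_p\cdot\nu$.

Over $G_1$, the module $L(\mu+p\gamma)$ is a direct sum of copies of $L(\mu)$. By [J3, II.7.15], it equals $T_0^\nu L'$ for a simple module $L'\in\mathrm{Rep}_0$. Thus $\operatorname{Ext}(K,L')_{\mathfrak p}\ne0$.

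By Lemma 6.1, $\operatorname{Ext}(K,E)_{\mathfrak p}\ne0$ for some test complex $E$. By adjunction and Lemma 6.2, the complex $T_0^\nu E$ has the required properties. ∎

## 7. Higher Frobenius kernels

We prove Theorem C by Sobaje's argument [S1], with a degree estimate that is uniform in the type. We use three known results.

1. By [SFB, 6.8 and 7.2], the $G_r$-support variety of $M$ consists of the homomorphisms $\varphi:\mathbb G_{a(r)}\to G$ for which the coefficient of $t^{p^{r-1}}$ in $\varphi(t)$ does not act freely on $M$. The variety of a tensor product is the intersection of the varieties.

2. For $p\ge h$ there is a $G$-equivariant exponential on nilpotent elements, defined over $\mathbb F_p$. The formula $\varphi(t)=\prod_j\exp(t^{p^j}x_j)$ identifies these homomorphisms with commuting nilpotent tuples $(x_0,\dots,x_{r-1})$ [S2]. Every such tuple is conjugate into $\mathfrak u^r$ [LMT].

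3. If $x$ and $y$ are commuting operators with $x^p=0$ and $y^{p-1}=0$, then $x$ acts freely if and only if $x+y$ does ([CLN, Prop. 8]; see [S1, Lemma 2.1]).

Let $\mu$ be restricted, and take a tuple in $\mathfrak u^r$. On $L(\mu)$ write $\exp(tx)=\sum_mt^mx^{(m)}$. The map $x\mapsto x^{(m)}$ on $\mathfrak u$ is $T$-equivariant and homogeneous of degree $m$. So $x^{(m)}$ raises the height of weights by at least $m$.

The coefficient of $t^{p^{r-1}}$ in $\varphi(t)$ is $x_{r-1}+y$. Here $y$ commutes with $x_{r-1}$ and is a sum of products
$$\prod_{j\le r-2}x_j^{(m_j)}\qquad\text{with}\quad\sum_j m_jp^j=p^{r-1}.$$
In each product $\sum_j m_j\ge p$. So $y$ raises heights by at least $p$.

The heights of the weights of $L(\mu)$ differ by at most
$$\sum_{\alpha>0}\langle\mu,\alpha^\vee\rangle\le(p-1)\kappa<p(p-1).$$
Hence $y^{p-1}=0$. By (3) and Theorem A, $\varphi$ lies in the variety of $L(\mu)$ exactly when $x_{r-1}\in\mathcal C_\mu$.

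Let $F$ denote the Frobenius map. For $i<r$, the homomorphism $F^i\circ\varphi$ corresponds to the tuple $(0,\dots,0,F^ix_0,\dots,F^ix_{r-1-i})$. The variety $\mathcal C_\mu$ is defined over $\mathbb F_p$. So $\varphi$ lies in the variety of the twist $L(\mu)^{[i]}$ exactly when $x_{r-1-i}\in\mathcal C_\mu$. Twists with $i\ge r$ are trivial on $G_r$.

Steinberg's tensor product theorem and (1) now give Theorem C. ∎
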